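\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\xx}{\langle x\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}

\title{Entire Solutions with Prescribed Harmonic Asymptotics\\ for an Elliptic System Modeling Phase Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the system
\[
\Delta u=uv^2,\qquad \Delta v=vu^2,\qquad u,v>0\quad\mbox{in }\R^n,\ n\geq2.
\]
For every harmonic polynomial $P$ of degree $d\ge1$, with no assumption of symmetry or homogeneity, we construct a solution equal to $(P^+,P^-)$ up to an error $O(|x|^{(d-1)/2})$, with an additional logarithm when $d$ is odd. Conversely, every solution with polynomial growth has this form, so its blow-down limit is unique. The exponent $(d-1)/2$ is optimal for every such solution. We also obtain solutions asymptotic to any non-polynomial entire harmonic function, and planar solutions whose interface consists of $d$ disjoint curves. The proofs rest on a sharp local estimate for the distance from $u-v$ to the harmonic functions, and on Borsuk's theorem.
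\end{abstract}

\section{Introduction and Main Results}

A mixture of two Bose-Einstein condensates is described by the Gross-Pitaevskii equations
\[
-\Delta u+\alpha u^3+\Lambda v^2u=\lambda_1u,\qquad -\Delta v+\beta v^3+\Lambda u^2v=\lambda_2v .
\]
When the repulsion $\Lambda$ is large, the densities overlap only in a thin layer. A magnification of this layer leads to
\begin{equation}\label{main}
\Delta u=uv^2,\qquad \Delta v=vu^2,\qquad u,v>0
\end{equation}
in $\R^n$; see \cite{BLWZ,SZ4}. The growth of a solution is measured by its Almgren frequency
\[
N(r):=\frac{r\int_{B_r}|\nabla u|^2+|\nabla v|^2+u^2v^2}{\int_{\partial B_r}u^2+v^2},
\]
which is a nondecreasing function of $r$.

Slowly growing solutions are well understood. Noris-Tavares-Terracini-Verzini \cite{NTTV} ruled out growth of order less than one. Berestycki-Lin-Wei-Zhao \cite{BLWZ} found a one-dimensional solution, and Berestycki-Terracini-Wang-Wei \cite{BTWW} proved that it is unique up to the invariances of the system. Wang \cite{W1,W2} showed that all solutions with linear growth are one-dimensional.

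The study of faster growth began in \cite{BTWW}. It is shown there that, if $N$ is bounded, then the normalized blow-downs of $(u,v)$ converge along subsequences to $(\Psi^+,\Psi^-)$, with $\Psi$ a homogeneous harmonic polynomial. The main result of that paper, \cite[Theorem 1.3]{BTWW}, realizes $\Psi=\mbox{Re}(z^d)$ by a solution in $\R^2$ with dihedral symmetry. Soave-Zilio \cite{SZ3} extended the construction to higher dimensions. Given an admissible group of isometries which exchanges the components, they obtain an equivariant solution with the least growth that the group allows; an example is $\Psi=x_1\cdots x_n$. In \cite{SZ1} they found solutions which are periodic in one variable and grow exponentially in another.

In all these constructions $v$ is an isometric copy of $u$, and the a priori bounds come from the symmetry. They cannot produce a limit such as $x_1^2+x_2^2-2x_3^2$, whose positive and negative sets are not congruent. To our knowledge, it has remained open which polynomials $\Psi$ occur, and whether $\Psi$ can depend on the subsequence when $d\geq2$. For the system $\Delta u=\Delta v=uv$ every harmonic polynomial occurs (Conti-Terracini-Verzini \cite{CTV}), but there $u-v$ is exactly harmonic.

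Our first result removes all restrictions on the polynomial and on the dimension. Throughout the paper $n\ge2$, $\xx:=\max\{1,|x|\}$, and $\|P\|$ is the quadratic mean of $P$ on $\partial B_1$. For an integer $d\geq1$ and $r\geq1$ we put
\[
\mu:=\frac{d-1}{2},\qquad
\omega_d(r):=\begin{cases} r^{\mu}&\mbox{if $d$ is even},\\ r^{\mu}(1+\log r)&\mbox{if $d$ is odd}.\end{cases}
\]

\begin{thm}\label{thm:exist}
Let $P$ be any harmonic polynomial of degree $d\geq1$ in $\R^n$. There is an entire solution $(u,v)$ of \eqref{main} such that
\begin{enumerate}
\item $|u-P^+|+|v-P^-|\leq C(n,d)\,(1+\|P\|)^{1/2}\,\omega_d(\xx)$ in $\R^n$;
\item on $\partial B_1$, the functions $u-v$ and $P$ have the same spherical harmonic components of degree at most $\mu$;
\item if $T\in O(n)$ and $P\circ T=P$, then $(u,v)\circ T=(u,v)$; if $P\circ T=-P$, then $(u,v)\circ T=(v,u)$;
\item $N(r)\leq d$ for all $r>0$, and $N(r)\to d$ as $r\to\infty$.
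\end{enumerate}
\end{thm}

By the first two properties, different polynomials give different solutions. The theorem therefore yields new solutions even in the plane. There the polynomials of degree $d$ depend on $2d+1$ parameters, whereas rigid motions and scalings of the solution in \cite{BTWW} account for at most four.

The second result shows that no other asymptotic behavior is possible, and that the exponent $\mu$ cannot be lowered.

\begin{thm}\label{thm:asymp}
Let $(u,v)$ be an entire solution of \eqref{main} with at most polynomial growth. Then there are a harmonic polynomial $P$ of some degree $d\geq1$ and a constant $C$ such that
\begin{equation}\label{expansion}
|u-P^+|+|v-P^-|\leq C\omega_d(\xx)\quad\mbox{in }\R^n ,
\end{equation}
and $N(r)\to d$ as $r\to\infty$. In particular, if $P_d$ is the leading part of $P$, the whole family $R^{-d}(u(Rx),v(Rx))$ converges locally uniformly to $(P_d^+,P_d^-)$ as $R\to\infty$. Moreover,
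\begin{equation}\label{optimal}
\liminf_{r\to\infty}\ r^{-\mu}\sup_{B_r}\min\{u,v\}>0 .
\end{equation}
\end{thm}

Observe that the left side of \eqref{expansion} is at least $\min\{u,v\}$, whatever function is put in the place of $P$.

The construction is not limited to polynomials.

\begin{thm}\label{thm:entire}
Let $h$ be a harmonic function in $\R^n$ which is not a polynomial, let $m(r)$ be its quadratic mean on $\partial B_r$, and let $\theta\in(1/2,1)$. There are an entire solution $(u,v)$ of \eqref{main} and a set $\mathcal E\subset[1,\infty)$ with $\int_{\mathcal E}dr/r<\infty$ such that
\[
\sup_{B_r}\big(|u-h^+|+|v-h^-|\big)\leq C(n,\theta)\,m(r)^{\theta}\qquad\mbox{for all }r\in[1,\infty)\setminus\mathcal E.
\]
\end{thm}

For these solutions $\sup_{B_r}(u+v)\geq m(r/2)/2$ when $r$ is large. Hence \eqref{main} has solutions of arbitrarily fast growth.

Open problem 4 of \cite{BTWW} asks for planar solutions whose interface $\{u=v\}$ contains several disjoint curves, in analogy with the multiple-front solutions of the Allen-Cahn equation. The periodic solutions of \cite{SZ1} have infinitely many fronts. We obtain any finite number, as a special case of the next result.

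\begin{thm}\label{thm:interface}
Let $P$ be a harmonic polynomial of degree $d\geq1$. Assume that $\nabla P\neq0$ on $\{P=0\}$ and $\nabla P_d\neq0$ on $\{P_d=0\}\setminus\{0\}$. If $\lambda$ is large and $(u,v)$ is given by Theorem \ref{thm:exist} for $\lambda P$, then $\{u=v\}$ is a smooth hypersurface isotopic to $\{P=0\}$. In particular, for $n=2$ and $P=\mbox{\rm Re}(z^d)-1$, it consists of exactly $d$ disjoint unbounded smooth curves.
\end{thm}

All four theorems depend on the following local estimate.

\begin{thm}\label{thm:local}
Let $(u,v)$ solve \eqref{main} in $B_{2r}$, with $u,v\leq M$. Then there is a harmonic function $h$ in $B_r$ such that
\[
|u-h^+|+|v-h^-|\leq C(n)\,(M/r)^{1/2}\quad\mbox{in }B_r .
\]
\end{thm}

Equivalently, bounded positive solutions of $\Delta u=\Lambda uv^2$, $\Delta v=\Lambda vu^2$ lie locally within $C\Lambda^{-1/4}$ of a pair $(h^+,h^-)$. That this distance tends to zero is known from \cite{NTTV,TT,DWZ}, and the bound $\min\{u,v\}\leq C\Lambda^{-1/4}$ is due to Soave-Zilio \cite{SZ4}. Quantitative estimates near a flat interface were obtained by Wang \cite{W2,W3}. Theorem \ref{thm:local} needs no flatness, and it holds across the singular set of the interface.

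Let us describe the method and its sources. For Theorem \ref{thm:local} we build barriers from the one-dimensional solution with a variable amplitude. The same profile is used in the gluing constructions of \cite{AS,KPV}, and the ordering of pairs is the one used for sliding in \cite[Section 2]{BTWW}. The barriers enter a compactness argument of the kind used for improvement of flatness in \cite{Sa,DS,W2}, combined with an absorption over small balls in the spirit of \cite{Si}. Singular points are handled by scaling: there $M/r$ tends to zero with $r$, so the estimate improves itself.

For existence we do not minimize the energy. We leave the boundary value of $u-v$ on a large sphere free in the space of harmonic polynomials of degree at most $d$, and we prescribe instead the same number of spherical harmonics on interior spheres. Prescribing different modes at different radii is a device familiar from \cite{CHS}. The exchange of $u$ and $v$ makes the resulting problem odd, and Borsuk's theorem solves it. The a priori bound holds because the error in Theorem \ref{thm:local} is sublinear in $M$.

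We leave two questions unanswered.

\medskip\noindent
{\bf Open problem 1.} Do properties 1 and 2 of Theorem \ref{thm:exist} determine the solution? With Theorem \ref{thm:asymp}, uniqueness would complete the classification asked for in Open problem 3 of \cite{BTWW}.

\medskip\noindent
{\bf Open problem 2.} Is the logarithm in $\omega_d$ needed for some odd $d\geq3$? For $d=1$ it is not, by \cite{W2}.

\section{Preliminaries}

We always write $w:=u-v$. Since $u=w^++\min\{u,v\}$ and $v=w^-+\min\{u,v\}$, every function $h$ satisfies
\begin{equation}\label{uvw}
|w-h|\leq|u-h^+|+|v-h^-|\leq|w-h|+2\min\{u,v\}.
\end{equation}
If $(u,v)$ solves \eqref{main}, then $M^{-1}(u,v)(x_0+rx)$ solves
\begin{equation}\label{eps}
\eps^4\Delta u=uv^2,\qquad \eps^4\Delta v=vu^2,\qquad u,v>0,
\end{equation}
with $\eps=(Mr)^{-1/2}$. We shall use three known results.

\begin{prop}\label{compact}
Let $(u_k,v_k)$ be a locally uniformly bounded sequence of solutions of \eqref{eps} in a domain of $\R^n$, with $\eps=\eps_k$. Then the gradients are locally uniformly bounded. If $\eps_k\to0$, a subsequence converges locally uniformly to $(h^+,h^-)$, where $h$ is harmonic.
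\end{prop}

The gradient bound is proved in \cite{SZ2}, in every dimension for this system. For the limit see \cite{NTTV,TT,DWZ}, and also \cite[Section 2]{W1}.

\begin{prop}[{\cite[Propositions 5.2 and 5.3]{BTWW}}]\label{almgren}
Let $(u,v)$ be a smooth solution of \eqref{main} in $\overline{B_R}$, and let $H(r):=r^{1-n}\int_{\partial B_r}u^2+v^2$. Then $N$ is nondecreasing and $H'/H\geq2N/r$. If $N(R)\leq\gamma$, then
\begin{equation}\label{doubling}
H(r)\leq e^{\gamma}r^{2\gamma}H(1)\qquad\mbox{for }1\leq r\leq R .
\end{equation}
\end{prop}

\begin{prop}[\cite{BLWZ,BTWW,W2}]\label{oneD}
System \eqref{main} has a solution $(U,V)$ on $\R$ with $V(t)=U(-t)$, $U'>0$, $U(-\infty)=0$ and $U'(+\infty)=1$. Every solution in $\R^n$ with $u+v\leq C\xx$ has the form $\lambda(U,V)(\lambda\,\nu\cdot x+t_0)$, with $\lambda>0$, $|\nu|=1$ and $t_0\in\R$.
\end{prop}

Near $-\infty$ we have $U''\geq U$, so $U$ decays exponentially there. Hence $UV$ and $U''=UV^2$ decay exponentially at both ends. Integrating, we find that
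\begin{equation}\label{profile}
U-t^+,\qquad U-tU',\qquad t^2U'',\qquad UV\qquad\mbox{are bounded on }\R .
\end{equation}

The next bound is essentially \cite[Theorem 1.1]{SZ4}. We give the short proof.

\begin{lem}\label{lem:min}
If $(u,v)$ solves \eqref{eps} in $B_2$ and $u,v\leq1$, then $\min\{u,v\}\leq C(n)\eps$ in $B_{3/2}$.
\end{lem}
\begin{proof}
By Proposition \ref{compact}, $u$ and $v$ have a Lipschitz constant $L=L(n)\geq2$ in $B_{7/4}$. Let $x\in B_{3/2}$, $m=\min\{u(x),v(x)\}$ and $\rho=m/(2L)$. In $B_\rho(x)$ we have $u,v\geq m/2$, so $\Delta u\geq m^3/(8\eps^4)$. Comparing $u(x)$ with the mean of $u$ on $\partial B_\rho(x)$ gives $\rho^2m^3/(16n\eps^4)\leq L\rho$. Thus $m^4\leq32nL^2\eps^4$.
\end{proof}

For a ball $B$ we set
\[
D(w;B):=\inf\big\{\sup\nolimits_B|w-h|\ :\ h\mbox{ harmonic in }B\big\}.
\]

\begin{lem}\label{lem:patch}
If $0<\rho\leq r$, then $D(w;B_r)\leq C(n)(r/\rho)^2\sup_{|x|\leq r}D(w;B_\rho(x))$.
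\end{lem}
\begin{proof}
Let $A$ be larger than the supremum. Take a partition of unity $\{\chi_i\}$ near $\overline{B_r}$, with bounded overlap, such that $\chi_i$ is supported in $B_{\rho/2}(x_i)$, $|x_i|\leq r$, and $\rho|\nabla\chi_i|+\rho^2|\Delta\chi_i|\leq C$. Choose $h^i$ harmonic with $|w-h^i|\leq A$ in $B_\rho(x_i)$, and let $f=\sum\chi_ih^i$. Then $|w-f|\leq A$ in $B_r$. Where the supports of $\chi_i$ and $\chi_l$ meet, interior estimates give $|h^i-h^l|+\rho|\nabla(h^i-h^l)|\leq CA$. So, on the support of $\chi_l$,
\[
|\Delta f|=\Big|\sum_i 2\nabla\chi_i\cdot\nabla(h^i-h^l)+(h^i-h^l)\Delta\chi_i\Big|\leq CA\rho^{-2}.
\]
By the maximum principle, $f$ differs from its harmonic replacement in $B_r$ by at most $CAr^2\rho^{-2}$.
\end{proof}

\section{Harmonic approximation: Proof of Theorem \ref{thm:local}}

We first show that $w$ obeys a comparison principle, up to an error of order $\eps$, against subharmonic functions without critical points.

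\begin{lem}\label{lem:comp}
Given $L\geq1$ and $\rho\in(0,1)$, there are $K,\eps_0>0$ with the following property. Let $\eps<\eps_0$, and let $(u,v)$ solve \eqref{eps} near $\overline{B_{2\rho}}$, with $u,v\leq1$ and $\min\{u,v\}\leq L\eps$. Let $\varphi$ satisfy
\[
\|\varphi\|_{C^4}\leq L,\qquad|\nabla\varphi|\geq1/L,\qquad\Delta\varphi\geq K\eps\qquad\mbox{in }\overline{B_{2\rho}} .
\]
If $w\geq\varphi+K\eps$ in $\overline{B_{2\rho}}\setminus B_\rho$, then $w\geq\varphi-K\eps$ in $B_\rho$.
\end{lem}

\begin{proof}
{\bf Step 1. The barriers.} For $s\in[-L-2,0]$ put $\varphi_s=\varphi+s$ and
\[
a=|\nabla\varphi|,\qquad b=-\frac{\nabla\varphi\cdot\nabla a}{6a^3},\qquad\alpha=a^{1/2}e^{b\varphi_s},\qquad t=\frac{\varphi_s}{\eps\alpha},
\]
\[
X=\eps\alpha\,U(t),\qquad Y=\eps\alpha\,V(t).
\]
The function $\alpha$ is bounded in $C^2$ and bounded away from zero, by constants depending only on $n$ and $L$. Differentiation gives
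\[
\Delta X-\frac{XY^2}{\eps^4}=U'(t)\Delta\varphi+\eps\big(U(t)-tU'(t)\big)\Delta\alpha
+\frac{U''(t)}{\eps\alpha}\Big(\Big|\nabla\varphi-\varphi_s\frac{\nabla\alpha}{\alpha}\Big|^2-\alpha^4\Big).
\]
By the choice of $b$,
\[
\Big|\nabla\varphi-\varphi_s\frac{\nabla\alpha}{\alpha}\Big|^2
=a^2-\varphi_s\Big(\frac{\nabla\varphi\cdot\nabla a}{a}+2ba^2\Big)+O(\varphi_s^2)
=a^2(1+4b\varphi_s)+O(\varphi_s^2),
\]
and $\alpha^4=a^2e^{4b\varphi_s}$ has the same expansion. Their difference is therefore $O(\varphi_s^2)=O(\eps^2t^2)$. The same computation applies to $Y$. By \eqref{profile}, there is $C_0=C_0(n,L)$ such that
\begin{equation}\label{XY}
\Delta X\geq\frac{XY^2}{\eps^4}+K\eps U'(t)-C_0\eps,\qquad
\Delta Y\leq\frac{YX^2}{\eps^4}-K\eps U'(-t)+C_0\eps,
\end{equation}
\begin{equation}\label{XYclose}
|X-\varphi_s^+|+|Y-\varphi_s^-|\leq C_0\eps,\qquad\alpha^2U(t)V(t)\leq C_0 .
\end{equation}
Let $\eta=\big((|x|^2-\rho^2)^+\big)^3$. Since $\Delta\eta\leq C(n)\eta^{1/3}$, Young's inequality allows us to assume also that $\eps^2\Delta\eta\leq\eta+C_0\eps^3$. Set $\kappa=2C_0+2$ and $\delta=\kappa\eps^3+\eta$. Then
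\begin{equation}\label{delta}
\delta>C_0\eps^3+\eps^2\Delta\delta .
\end{equation}
Fix $t_0=t_0(n,L)$ such that $\alpha^2V(t)(V(t)-2U(t))\geq1$ whenever $t\leq-t_0$. Then fix $K\geq2(L+C_0+1)$ with $KU'(-t_0)>2\kappa C_0+C_0+1$. Since $U'$ is positive and increasing, we have for all values of $t$
\begin{equation}\label{Kchoice}
KU'(t)+\kappa\alpha^2V(t)\big(V(t)-2U(t)\big)>C_0+1 .
\end{equation}

\medskip\noindent
{\bf Step 2. Sliding.} We claim that, if $\eps$ is small, then for all $s\in[-L-2,0]$
\begin{equation}\label{order}
u>X-\delta\quad\mbox{and}\quad v<Y+\delta\qquad\mbox{in }\overline{B_{2\rho}} .
\end{equation}
For $s=0$ this gives $w\geq\varphi-C_0\eps-2\kappa\eps^3$ in $B_\rho$, which proves the lemma.

For $s=-L-2$ we have $\varphi_s\leq-2$. Hence $Y>1$ and $X\leq Ce^{-c/\eps}<\delta$, so \eqref{order} holds. Suppose the claim is false, and take the least $s$ for which \eqref{order} fails. Then both inequalities hold in the non-strict form, and one of them is an equality at some point $\bar x$. All quantities below are evaluated at $\bar x$.

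\medskip\noindent
{\bf Step 3. There is no contact in $B_\rho$.} In this ball $\delta=\kappa\eps^3$ is constant. If $u=X-\delta$, then
\[
\eps^4\Delta X\leq\eps^4\Delta u\leq(X-\delta)(Y+\delta)^2\leq XY^2-\delta Y(Y-2X)+\delta^2X .
\]
With \eqref{XY} this yields $KU'(t)+\kappa\alpha^2V(V-2U)\leq C_0+\kappa^2\eps X$. As $X$ is bounded, this contradicts \eqref{Kchoice} for small $\eps$.

If $v=Y+\delta$, we use $u^2\geq((X-\delta)^+)^2\geq X^2-2\delta X$ to get
\[
\eps^4\Delta Y\geq\eps^4\Delta v\geq YX^2+\delta X(X-2Y)-2\delta^2X .
\]
Hence $KU'(-t)+\kappa\alpha^2U(U-2V)\leq C_0+2\kappa^2\eps X$, which contradicts \eqref{Kchoice} at $-t$.

\medskip\noindent
{\bf Step 4. There is no contact in $\overline{B_{2\rho}}\setminus B_\rho$.} In this region $w\geq\varphi_s+K\eps$.

Assume first that $\varphi_s\geq-K\eps/2$. Then $u\geq w\geq\varphi_s^++K\eps/2\geq X+\eps$, so the equality must be $v=Y+\delta$. As $w>0$, we have $\delta<v\leq L\eps$. Since $\delta\geq27\rho^6$ on $\partial B_{2\rho}$, the point $\bar x$ is interior for small $\eps$. By \eqref{XY},
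\[
YX^2+\delta\eps^2\leq vu^2=\eps^4\Delta v\leq\eps^4\Delta(Y+\delta)\leq YX^2+C_0\eps^5+\eps^4\Delta\delta ,
\]
contrary to \eqref{delta}.

Assume next that $\varphi_s<-K\eps/2$. Then $v\leq w^-+L\eps\leq\varphi_s^--K\eps/2+L\eps\leq Y-\eps$. So $Y\geq\eps$, and the equality must be $u=X-\delta$. Now $\delta<X\leq C_0\eps$, and again $\bar x$ is interior. Thus
\[
XY^2-\delta\eps^2\geq uv^2=\eps^4\Delta u\geq\eps^4\Delta(X-\delta)\geq XY^2-C_0\eps^5-\eps^4\Delta\delta ,
\]
contrary to \eqref{delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\Theta(\eps)$ be the supremum of $D(w;B_1)/\eps'$ over all $\eps'\geq\eps$ and all solutions of \eqref{eps} in $B_2$, with parameter $\eps'$, such that $u,v\leq1$. The function $\Theta$ is nonincreasing and $\Theta(\eps)\leq1/\eps$. By scaling, \eqref{uvw} and Lemma \ref{lem:min}, it suffices to show that $\Theta$ is bounded.

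Suppose it is not. Then there are such solutions $(u_k,v_k)$, with parameters $\eps_k$, for which
\[
D_k:=D(w_k;B_1)\geq\tfrac12\,\eps_k\Theta(\eps_k),\qquad D_k/\eps_k\to\infty .
\]
In particular $\eps_k\to0$. By Proposition \ref{compact} we may assume that $(u_k,v_k)\to(h^+,h^-)$ locally uniformly in $B_2$, with $h$ harmonic. Hence $D_k\to0$.

\medskip\noindent
{\bf Step 1. Normalization.} Suppose that $u_k,v_k\leq m\leq1$ in a ball $B_{2\rho}(x)\subset B_2$. The pair $m^{-1}(u_k,v_k)(x+\rho\,\cdot)$ solves \eqref{eps} with parameter $\eps_k(m\rho)^{-1/2}\geq\eps_k$. Therefore
\begin{equation}\label{smallballs}
D(w_k;B_\rho(x))\leq(m/\rho)^{1/2}\eps_k\Theta(\eps_k)\leq2(m/\rho)^{1/2}D_k .
\end{equation}
If $h\equiv0$, we can use this with $\rho=1/4$, $|x|\leq1$ and $m=m_k\to0$. Lemma \ref{lem:patch} then gives $D_k=o(D_k)$, which is absurd. So $h\not\equiv0$.

Next we use \eqref{smallballs} with $\rho=1/4$, $|x|\leq3/2$ and $m=1$. Lemma \ref{lem:patch} provides harmonic functions $h^k$ in $B_{3/2}$ such that
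\[
z_k:=\frac{w_k-h^k}{D_k}\qquad\mbox{satisfies}\qquad|z_k|\leq C\ \mbox{ in }B_{3/2},\qquad D(z_k;B_1)=1 .
\]
Note that $h^k\to h$ in $C^\infty_{loc}(B_{3/2})$. We shall prove that a subsequence of $z_k$ converges uniformly in $B_1$ to a harmonic function. This contradicts $D(z_k;B_1)=1$.

\medskip\noindent
{\bf Step 2. Points where $h\neq0$.} Locally in $\{h>0\}$ we have $u_k\geq c>0$, so $\Delta v_k\geq c^2\eps_k^{-4}v_k$. The usual exponential barrier gives $v_k\leq C\exp(-c'\eps_k^{-2})$ locally in this set. The same holds for $u_k$ in $\{h<0\}$. Since $|\Delta w_k|\leq\eps_k^{-4}\min\{u_k,v_k\}$ and $D_k\geq\eps_k$, it follows that $\Delta z_k\to0$ locally uniformly in $B_{3/2}\cap\{h\neq0\}$. We pass to a subsequence along which $z_k$ converges locally uniformly in this set to a harmonic function $z$.

In $B_{3/2}$ define the half-relaxed limits of Barles-Perthame \cite{BP},
\[
\underline z(x)=\liminf_{k\to\infty,\ y\to x}z_k(y),\qquad\overline z(x)=\limsup_{k\to\infty,\ y\to x}z_k(y).
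\]
They are bounded, and respectively lower and upper semicontinuous. Both equal $z$ outside the null set $\{h=0\}$.

\medskip\noindent
{\bf Step 3. Regular points of the interface.} Let $\Sigma=\{h=0,\ \nabla h=0\}$. We claim that $\underline z$ is superharmonic in $B_{3/2}\setminus\Sigma$. It is enough to check this in the viscosity sense. Suppose that $\psi$ is a quadratic polynomial with $\Delta\psi>0$, and that $\underline z-\psi$ has a strict local minimum, equal to zero, at $x_0\notin\Sigma$. By Step 2 we have $h(x_0)=0$, so $\nabla h(x_0)\neq0$. Choose $\rho,\sigma>0$ so small that $\nabla h\neq0$ in $\overline{B_{2\rho}(x_0)}\subset B_{3/2}$, and $\underline z\geq\psi+4\sigma$ in the annulus $\overline{B_{2\rho}(x_0)}\setminus B_\rho(x_0)$. For large $k$ we then have $z_k\geq\psi+3\sigma$ in this annulus. Put
\[
\varphi^k=h^k+D_k(\psi+2\sigma).
\]
For large $k$, these functions are bounded in $C^4$ and their gradients are bounded away from zero in $\overline{B_{2\rho}(x_0)}$. Also $\Delta\varphi^k=D_k\Delta\psi$, and $w_k\geq\varphi^k+\sigma D_k$ in the annulus. Since $D_k/\eps_k\to\infty$, Lemmas \ref{lem:min} and \ref{lem:comp} give $w_k\geq\varphi^k-K\eps_k$ in $B_\rho(x_0)$. So $z_k\geq\psi+\sigma$ there for large $k$. This contradicts $\underline z(x_0)=\psi(x_0)$ and proves the claim.

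Exchanging $u$ and $v$, we see that $\overline z$ is subharmonic in $B_{3/2}\setminus\Sigma$. As $\overline z=\underline z$ almost everywhere, the mean value inequalities give $\overline z\leq\underline z$ in this set. So the two limits coincide there and are harmonic.

\medskip\noindent
{\bf Step 4. Singular points.} Let $h$ vanish to order exactly $l\geq2$ at some point. Then some derivative $g$ of $h$ of order $l-2$ has a nonzero Hessian at that point. This Hessian has trace zero, so its rank is at least two. All points of order $l$ lie in $\{\nabla g=0\}$. It follows that the closed set $\Sigma$ is covered by countably many smooth submanifolds of codimension two. Such a set is polar, and hence removable for bounded harmonic functions (see \cite[Chapter 5]{AG}). Thus $z$ extends harmonically to $B_{3/2}$, and $\underline z=\overline z=z$ outside $\Sigma$.

Let $x_0\in\Sigma\cap B_{3/2}$, and let $\rho$ be small. In $B_{2\rho}(x_0)$ we have $|h|\leq C\rho^2$, with $C$ independent of $\rho$. So \eqref{smallballs} applies with $m=2C\rho^2$ for large $k$, and it gives $D(z_k;B_\rho(x_0))\leq C\rho^{1/2}$. If $y_k\to x_0$, the mean value property then shows that, for large $k$,
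\[
\Big|z_k(y_k)-\frac1{|B_{\rho/2}|}\int_{B_{\rho/2}(y_k)}z_k\Big|\leq C\rho^{1/2}.
\]
By dominated convergence, the averages tend to $z(x_0)$. Letting $\rho\to0$, we obtain $\underline z(x_0)=\overline z(x_0)=z(x_0)$.

Thus $\underline z=\overline z=z$ in all of $B_{3/2}$. This means that $z_k\to z$ locally uniformly, which is the desired contradiction.
\end{proof}

\begin{coro}\label{cor:thin}
Let $0<\delta\leq1$, and let $(u,v)$ solve \eqref{main} in $B_{(1+\delta)r}$, with $u,v\leq M$. There is a function $h$, harmonic near $\overline{B_r}$, such that $|u-h^+|+|v-h^-|\leq C(n)\delta^{-5/2}(M/r)^{1/2}$ in $\overline{B_r}$.
\end{coro}
\begin{proof}
Apply Theorem \ref{thm:local} in the balls $B_{\delta r/2}(x)$ with $|x|\leq(1+\delta/4)r$. Then use Lemma \ref{lem:patch} in $B_{(1+\delta/4)r}$, and \eqref{uvw}.
\end{proof}

Theorem \ref{thm:local} also identifies the profile at a regular point of the interface. Closely related statements can be found in \cite{SZ4,W3}.

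\begin{coro}\label{cor:flat}
Let $(u_k,v_k)$ solve \eqref{eps} with $\eps_k\to0$, and converge uniformly near $x_0$ to $(h^+,h^-)$, where $h$ is harmonic and $\nabla h(x_0)\neq0$. If $x_k\to x_0$ and $w_k(x_k)=0$, then
\[
u_k(x_k)/\eps_k\to U(0)|\nabla h(x_0)|^{1/2},\qquad\nabla w_k(x_k)\to2U'(0)\nabla h(x_0).
\]
\end{coro}
\begin{proof}
Write $\nabla h(x_0)=a\nu$, with $a>0$ and $|\nu|=1$. In a fixed ball around $x_0$, Theorem \ref{thm:local} gives harmonic functions $h^k$ with $|u_k-(h^k)^+|+|v_k-(h^k)^-|\leq C\eps_k$. Then $h^k\to h$ in $C^2$ near $x_0$, and $|h^k(x_k)|\leq C\eps_k$. So the pairs $\eps_k^{-1}(u_k,v_k)(x_k+\eps_ky)$ are locally bounded solutions of \eqref{main}, and they are precompact in $C^2_{loc}(\R^n)$. Any limit $(\tilde u,\tilde v)$ satisfies
\[
|\tilde u-a(\nu\cdot y)^+|+|\tilde v-a(\nu\cdot y)^-|\leq C,\qquad\tilde u(0)=\tilde v(0).
\]
Both components are positive, by the strong maximum principle. By Proposition \ref{oneD}, the limit is $a^{1/2}(U,V)(a^{1/2}\nu\cdot y)$. We conclude by evaluating it and its gradient at $y=0$.
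\end{proof}

\section{Asymptotics at infinity: Proof of Theorem \ref{thm:asymp}}

Let $\mathcal H_j$ be the space of homogeneous harmonic polynomials of degree $j$. For a harmonic function $f$, we denote by $f_j\in\mathcal H_j$ its Taylor component of degree $j$ at the origin. For a continuous function $f$, let $\Pi_j^rf\in\mathcal H_j$ be its orthogonal projection in $L^2(\partial B_r)$. Then
\begin{equation}\label{proj}
\|\Pi^r_jf\|\leq r^{-j}\sup_{\partial B_r}|f|,\qquad\mbox{and}\qquad\Pi_j^rf=f_j\ \mbox{ if $f$ is harmonic near }\overline{B_r}.
\end{equation}
For $Q\in\mathcal H_j$ one has $\sup_{B_1}|Q|\leq(\dim\mathcal H_j)^{1/2}\|Q\|\leq C(1+j)^{n-1}\|Q\|$. Summing over $j$, we find that for $f$ harmonic in $B_r$ and $0<\delta\leq1$,
\begin{equation}\label{sum}
\sup_{|x|\leq e^{-\delta}r}|f|\leq C(n)\,\delta^{-n}\sup_{j\geq0}\ r^j\|f_j\| .
\end{equation}

\begin{lem}\label{lem:modes}
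Let $(u,v)$ solve \eqref{main} in $B_R$, with $u,v\leq M\xx^d$. There is $C=C(n,d)$ such that, for $1\leq r\leq r'\leq R/6$,
\begin{align}
\|\Pi_j^{r'}w-\Pi_j^rw\|&\leq CM^{1/2}r^{\mu-j}&&\mbox{if }j>\mu,\label{high}\\
\|\Pi_j^{r}w-\Pi_j^1w\|&\leq CM^{1/2}r^{-j}\omega_d(r)&&\mbox{if }j\leq\mu.\label{low}
\end{align}
\end{lem}
\begin{proof}
Theorem \ref{thm:local} in $B_{6r}$ gives a harmonic function $h^r$ with
\begin{equation}\label{hr}
|u-(h^r)^+|+|v-(h^r)^-|\leq CM^{1/2}r^\mu\quad\mbox{in }B_{3r}.
\end{equation}
By \eqref{proj}, $\|\Pi_j^{s}w-\Pi_j^rw\|\leq CM^{1/2}r^{\mu-j}$ for $r\leq s\leq2r$ and all $j$. We add these inequalities along dyadic radii. If $j\neq\mu$, then $|j-\mu|\geq1/2$ and the sum is geometric. The case $j=\mu$ occurs only for odd $d$, and it produces the logarithm.
\end{proof}

\begin{prop}\label{prop:expansion}
Let $(u,v)$ be an entire solution of \eqref{main} with $u,v\leq M\xx^d$. Then $\Pi_j^\infty w:=\lim_{r\to\infty}\Pi_j^rw$ exists for $j>\mu$, and it vanishes for $j>d$. The polynomial
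\[
P:=\sum_{j\leq\mu}\Pi_j^1w+\sum_{\mu<j\leq d}\Pi_j^\infty w
\]
satisfies $|u-P^+|+|v-P^-|\leq C(n,d)M^{1/2}\omega_d(\xx)$ in $\R^n$.
\end{prop}
\begin{proof}
The limits exist by \eqref{high}, and they vanish for $j>d$ by \eqref{proj}. Let $r\geq1$. By \eqref{hr} and Lemma \ref{lem:modes}, for every $j\geq0$,
\[
\|(h^r-P)_j\|\leq\|\Pi_j^{2r}(h^r-w)\|+\|\Pi_j^{2r}w-P_j\|\leq CM^{1/2}(2r)^{-j}\omega_d(r).
\]
By \eqref{sum}, $|h^r-P|\leq CM^{1/2}\omega_d(r)$ in $\overline{B_r}$. Together with \eqref{hr} for $r=\xx$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asymp}]
Let $d$ be the least positive integer such that $u+v=O(\xx^d)$. Proposition \ref{prop:expansion} gives \eqref{expansion} with $\deg P\leq d$. Suppose that $\deg P<d$. If $d\geq2$, then $u+v=O(\xx^{d-1})$, against the choice of $d$. If $d=1$, then $u+v\leq C(1+\log\xx)$, and Theorem \ref{thm:local} with $r\to\infty$ gives $\min\{u(0),v(0)\}=0$, which is false. So $\deg P=d$, and the convergence of the blow-down family follows.

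In particular, $H(r)/r^{2d}$ has a finite positive limit. Since $N$ is nondecreasing and $H'/H\geq2N/r$, we get $N\leq d$. By \eqref{doubling}, the limit of $N$ cannot be less than $d$.

It remains to prove \eqref{optimal}. The polynomial $P_d$ changes sign. By Hopf's lemma and homogeneity, there is $x_0\in B_1$ with $P_d(x_0)=0$ and $\nabla P_d(x_0)\neq0$. The pair $R^{-d}(u,v)(Rx)$ solves \eqref{eps} with $\eps=R^{-(d+1)/2}$. As $P_d$ changes sign near $x_0$, the two components of this pair agree at points $x_R\to x_0$. By Corollary \ref{cor:flat},
\[
R^{-\mu}u(Rx_R)=R^{-\mu}v(Rx_R)\to U(0)|\nabla P_d(x_0)|^{1/2}>0 .\qedhere
\]
\end{proof}

\section{Existence: Proof of Theorem \ref{thm:exist}}

We prove a more flexible statement, which will be needed again in Section \ref{sec:entire}.

\begin{thm}\label{thm:modes}
Let $P$ be a harmonic polynomial of degree $d\geq1$. Let $\rho_0,\dots,\rho_d\in[1,\infty]$, with $\rho_j<\infty$ for $j\leq\mu$ and $\rho_d=\infty$. Then there is an entire solution of \eqref{main} such that $u+v=O(\xx^d)$ and
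\[
\Pi_j^{\rho_j}w=P_j\qquad\mbox{for }j=0,\dots,d .
\]
This solution has property 3 of Theorem \ref{thm:exist}.
\end{thm}

Let $\mathcal P=\mathcal H_0\oplus\dots\oplus\mathcal H_d$. For $R\geq12$ define $\mathcal L_R:C(\overline{B_R})\to\mathcal P$ by
\[
\mathcal L_Rw=\sum_{j=0}^d\Pi_j^{\min\{\rho_j,R/12\}}w .
\]
For $t\in[0,1]$ we consider the following problem, in which $g\in\mathcal P$ is one of the unknowns:
\begin{equation}\label{ball}
\left\{\begin{aligned}
&\Delta u=uv^2,\quad\Delta v=vu^2,\quad u,v>0&&\mbox{in }B_R,\\
&u-v=g,\quad uv=R^{-2}&&\mbox{on }\partial B_R,\\
&\mathcal L_R(u-v)=tP .
\end{aligned}\right.
\end{equation}
The boundary values of $u$ and $v$ are smooth, so solutions are smooth in $\overline{B_R}$. The boundary condition is chosen so that the frequency obeys an exact bound, although $(u,v)$ need not be a minimizer.

\begin{lem}\label{lem:freq}
Every solution of \eqref{ball} satisfies $N(R)\leq d$.
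\end{lem}
\begin{proof}
Only the first two lines of \eqref{ball} are used. Replacing $(u,v)$ by $R(u,v)(Rx)$, we may assume $R=1$. Let $\nabla_S$ denote the tangential gradient. The Pohozaev identity reads
\[
\int_{\partial B_1}(u_r^2+v_r^2)+(n-2)\int_{B_1}(|\nabla u|^2+|\nabla v|^2)+n\int_{B_1}u^2v^2
=\int_{\partial B_1}|\nabla_Su|^2+|\nabla_Sv|^2+u^2v^2 .
\]
Write $N=N(1)$ and $H=H(1)$. We have
\[
NH\leq\int_{B_1}|\nabla u|^2+|\nabla v|^2+2u^2v^2=\int_{\partial B_1}uu_r+vv_r .
\]
By the Cauchy-Schwarz inequality, the left side of the identity is at least $N^2H+(n-2)NH$.

On $\partial B_1$ we have $uv=1$. Hence $u^2+v^2=g^2+2$ and $\nabla_Su\cdot\nabla_Sv\leq0$. Since $g\in\mathcal P$, the right side of the identity is at most
\[
\int_{\partial B_1}\big(|\nabla_Sg|^2+1\big)\leq d(d+n-2)\int_{\partial B_1}(g^2+2)=d(d+n-2)H .
\]
Thus $N(N+n-2)\leq d(d+n-2)$, that is, $N\leq d$.
\end{proof}

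As $u$ and $v$ are subharmonic, $\sup_{B_r}(u+v)\leq CH(2r)^{1/2}$. So Lemma \ref{lem:freq} and \eqref{doubling} imply
\begin{equation}\label{growth}
u,v\leq C(n,d)H(1)^{1/2}\xx^d\quad\mbox{in }B_{R/2}.
\end{equation}

\begin{lem}\label{lem:apriori}
There are $R_0$ and $C_1$ such that $H(1)\leq C_1$ for every solution of \eqref{ball} with $R\geq R_0$ and $t\in[0,1]$.
\end{lem}
\begin{proof}
Otherwise there are solutions $(u_k,v_k)$, with parameters $R_k\to\infty$ and $t_k$, such that $M_k:=H_k(1)^{1/2}\to\infty$. The pairs $(u_k,v_k)/M_k$ solve \eqref{eps} with $\eps_k=M_k^{-1/2}$. By \eqref{growth} and Proposition \ref{compact}, a subsequence converges locally uniformly in $\R^n$ to $(h^+,h^-)$. Here $h$ is harmonic, $|h|\leq C\xx^d$ and $\int_{\partial B_1}h^2=1$. So $h$ is a nonzero element of $\mathcal P$.

On the other hand, Lemma \ref{lem:modes} in $B_{R_k/2}$ and the last condition in \eqref{ball} give
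\[
\|\Pi_j^1w_k-t_kP_j\|\leq CM_k^{1/2},\qquad j=0,\dots,d .
\]
The constant depends on the radii $\rho_j$ with $j\leq\mu$, but not on $k$. Dividing by $M_k$, we obtain $h_j=0$ for all $j\leq d$, a contradiction.
\end{proof}

\begin{prop}\label{prop:ball}
For $R\geq R_0$ and $t=1$, problem \eqref{ball} has a solution with property 3 of Theorem \ref{thm:exist}.
\end{prop}
\begin{proof}
Let $G$ be the group of all $T\in O(n)$ such that $P\circ T=\chi(T)P$ with $\chi(T)=\pm1$. Let $\mathcal X$ be the Banach space of pairs $(w,g)\in C(\overline{B_R})\times\mathcal P$ such that $(w,g)\circ T=\chi(T)(w,g)$ for all $T\in G$.

\medskip\noindent
{\bf Step 1. An odd fixed point problem.} Given $(w,g)\in\mathcal X$, we first solve
\[
\Delta s=\tfrac14s(s^2-w^2)^+\ \mbox{ in }B_R,\qquad s=(g^2+4R^{-2})^{1/2}\ \mbox{ on }\partial B_R .
\]
The right side is nondecreasing in $s$. Zero is a subsolution, and the maximum of the boundary datum is a supersolution. So there is a unique solution $s$. It lies between these two constants and belongs to $W^{2,p}(B_R)$ for every finite $p$. We then define $A=A(w,g)$ by
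\[
-\Delta A=\tfrac14w(s^2-w^2)^+\ \mbox{ in }B_R,\qquad A=g\ \mbox{ on }\partial B_R .
\]
By $W^{2,p}$ estimates and uniqueness, $A:\mathcal X\to C(\overline{B_R})$ is continuous and compact. The function $s$ depends only on $w^2$ and $g^2$. Hence it is $G$-invariant, $A\circ T=\chi(T)A$ for $T\in G$, and $A(-w,-g)=-A(w,g)$. Since $|w|(s^2-w^2)^+\leq s^3$, we can bound $\sup|A|$ in terms of $\|g\|$ and $R$, independently of $w$.

Suppose that $w=A(w,g)$, and put $u=(s+w)/2$ and $v=(s-w)/2$. Then
\[
\Delta u=(uv)^+v,\qquad\Delta v=(uv)^+u ,
\]
and on $\partial B_R$ we have $u,v>0$, $u-v=g$ and $uv=R^{-2}$. In the open set $\{u<0\}$ we have $v=s-u>0$, so $u$ is harmonic there. By the maximum principle, this set is empty. Likewise $v\geq0$, and the strong maximum principle gives $u,v>0$. Thus $(u,v)$ satisfies the first two lines of \eqref{ball}, and it has the required symmetries.

\medskip\noindent
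{\bf Step 2. The degree.} Define $F:\mathcal X\to\mathcal X$ by
\[
F(w,g)=\big(w-A(w,g),\ \mathcal L_Rw\big).
\]
This map is odd. It is a compact perturbation of the identity, because $\mathcal P$ has finite dimension. If $F(w,g)=(0,tP)$ with $t\in[0,1]$, Step 1 gives a solution of \eqref{ball}. By Lemmas \ref{lem:freq} and \ref{lem:apriori} and by \eqref{doubling}, it satisfies $H(R)\leq e^dR^{2d}C_1$. This bounds $g$, and hence also $w=A(w,g)$.

So there is a ball $\mathcal B\subset\mathcal X$, centered at the origin, such that $F\neq(0,tP)$ on $\partial\mathcal B$ for all $t\in[0,1]$. By the homotopy invariance of the Leray-Schauder degree,
\[
\deg(F,\mathcal B,(0,P))=\deg(F,\mathcal B,(0,0)).
\]
The right side is an odd integer, by Borsuk's theorem (see \cite[Section 8]{De}). Therefore the equation $F(w,g)=(0,P)$ has a solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modes}]
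Let $(u_R,v_R)$ be given by Proposition \ref{prop:ball}. By \eqref{growth} and Lemma \ref{lem:apriori}, $u_R,v_R\leq C\xx^d$ in $B_{R/2}$, with $C$ independent of $R$. Along a sequence $R\to\infty$, these pairs converge in $C^2_{loc}(\R^n)$ to a nonnegative solution $(u,v)$ with the same bound and the same symmetries.

If $\rho_j<\infty$, the identity $\Pi_j^{\rho_j}w_R=P_j$ holds for large $R$ and passes to the limit. If $\rho_j=\infty$, then $j>\mu$, and \eqref{high} gives $\|\Pi_j^rw_R-P_j\|\leq Cr^{\mu-j}$ for $1\leq r\leq R/12$. Letting $R\to\infty$ and then $r\to\infty$, we get $\Pi_j^\infty w=P_j$.

Each of $u$ and $v$ is either positive or identically zero. If one of them vanished, the other would be harmonic and nonnegative, hence constant. This is impossible because $\Pi_d^\infty w=P_d\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Apply Theorem \ref{thm:modes} with $\rho_j=1$ for $j\leq\mu$ and $\rho_j=\infty$ for $j>\mu$. Properties 2 and 3 hold, and the polynomial in Proposition \ref{prop:expansion} is the given $P$. Let $M$ be the least constant such that $u,v\leq M\xx^d$. That proposition gives $M\leq C\|P\|+CM^{1/2}$, with $C=C(n,d)$. Hence $M\leq C(1+\|P\|)$, and property 1 follows from the same proposition. Property 4 follows from Theorem \ref{thm:asymp} and the monotonicity of $N$.
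\end{proof}

\section{Arbitrary growth: Proof of Theorem \ref{thm:entire}}\label{sec:entire}

We apply Theorem \ref{thm:modes} to the Taylor polynomials of $h$. Each mode is prescribed at the radius where our bound for its error is smallest, and this makes the estimates independent of the degree.

Fix $1/2<\theta_1<\theta_2<\theta$, and an integer $k_0\geq1$ with $e^{k_0}\geq m(e)$. Let $d\geq1$ be one of the infinitely many integers with $h_d\neq0$, and let $P=h_0+\dots+h_d$. In this section $C$ depends only on $n$, $\theta_1$, $\theta_2$ and $\theta$.

\medskip\noindent
{\bf Step 1. Choice of the radii.} The quadratic mean of $P$ on $\partial B_r$ is
\[
m_d(r)=\Big(\sum_{j\leq d}\|h_j\|^2r^{2j}\Big)^{1/2}\leq m(r).
\]
The function $\tau\mapsto\log m_d(e^\tau)$ is convex and strictly increasing, and its slope tends to $d$. For integers $k\geq k_0$ define $\tau_k\geq1$, $t_k$ and $r_k\geq1$ by
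\[
m_d(e^{\tau_k})=e^k,\qquad t_k=\tau_k-k^{-2},\qquad r_k=e^{t_k}.
\]
The differences $t_{k+1}-t_k$ decrease to $1/d$, and
\begin{equation}\label{gap}
t_{k+1}-t_k\geq k^{-2}-(k+1)^{-2}\geq\tfrac12k^{-3}.
\end{equation}
By \eqref{sum} with $r=e^{\tau_k}$ and $\delta=k^{-2}$,
\begin{equation}\label{Pbound}
\sup_{B_{r_k}}|P|\leq Ck^{2n}e^k .
\end{equation}

For $j\geq0$ consider the sequence $f_j(k)=\theta_2k-jt_k$. It is convex, and its increments tend to $\theta_2-j/d$. If $j<\theta_2d$, it attains its minimum at some $k(j)\geq k_0$, and we put $\rho_j=r_{k(j)}$. If $j\geq\theta_2d$, it is nonincreasing, and we put $k(j)=\rho_j=\infty$. In both cases
\begin{equation}\label{between}
f_j(i)\leq f_j(k)\qquad\mbox{whenever $i$ lies between $k$ and $k(j)$}.
\end{equation}
Since $\mu<\theta_2d<d$, the radii $\rho_0,\dots,\rho_d$ are admissible in Theorem \ref{thm:modes}. Let $(u,v)$ be the resulting solution. Then $\Pi_j^{\rho_j}w=P_j$ for all $j\geq0$, both sides being zero for $j>d$.

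\medskip\noindent
{\bf Step 2. A bound independent of $d$.} Put
\[
M=\sup_{k\geq k_0}\ e^{-2\theta_1k}\sup_{B_{r_k}}\max\{u,v\}.
\]
This is finite, because $u+v=O(\xx^d)$, $\|h_d\|r_k^d\leq e^k$ and $2\theta_1>1$. By \eqref{gap} and Corollary \ref{cor:thin}, there are functions $h^k$, harmonic near $\overline{B_{r_k}}$, such that in this closed ball
\begin{equation}\label{hk}
|u-(h^k)^+|+|v-(h^k)^-|\leq Ck^{15/2}M^{1/2}e^{\theta_1k}\leq CM^{1/2}k^{-2}e^{\theta_2k}.
\end{equation}
Comparing $w$ with $h^{i+1}$ and using \eqref{proj}, we obtain
\[
\|\Pi_j^{r_{i+1}}w-\Pi_j^{r_i}w\|\leq CM^{1/2}i^{-2}e^{f_j(i)} .
\]
We add these inequalities for $i$ between $k$ and $k(j)$. By \eqref{between}, this gives $\|\Pi_j^{r_k}w-P_j\|\leq CM^{1/2}e^{f_j(k)}$. With \eqref{hk}, it follows that
\[
r_k^j\,\|(h^k-P)_j\|\leq CM^{1/2}e^{\theta_2k}\qquad\mbox{for all }j\geq0,\ k\geq k_0 .
\]
By \eqref{sum} and \eqref{gap}, $|h^{k+1}-P|\leq Ck^{3n}M^{1/2}e^{\theta_2k}$ in $B_{r_k}$. Using \eqref{hk} once more, we find
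\begin{equation}\label{final}
|u-P^+|+|v-P^-|\leq CM^{1/2}e^{\theta k}\quad\mbox{in }B_{r_k}.
\end{equation}
As $\theta<1<2\theta_1$, inequalities \eqref{Pbound} and \eqref{final} give $M\leq C+CM^{1/2}$. Hence $M\leq C$.

\medskip\noindent
{\bf Step 3. The limit.} Define $\bar\tau_k$ and $\bar r_k$ as in Step 1, with $m$ in place of $m_d$. Then $\bar r_k\to\infty$, and $\bar r_k\leq r_k$ for every $d$. By Step 2, along a sequence $d\to\infty$ the solutions converge in $C^2_{loc}(\R^n)$ to a nonnegative solution $(u,v)$, and
\[
|u-h^+|+|v-h^-|\leq Ce^{\theta k}\quad\mbox{in }B_{\bar r_k},\qquad k\geq k_0 .
\]
Let $\mathcal E$ be the union of $[1,e^{\bar\tau_{k_0}}]$ and the intervals $[\bar r_k,e^{\bar\tau_k}]$. Then $\int_{\mathcal E}dr/r\leq\bar\tau_{k_0}+\sum k^{-2}<\infty$. If $r\geq1$ and $r\notin\mathcal E$, then $e^{\bar\tau_{k-1}}<r<\bar r_k$ for some $k>k_0$. So $e^k\leq e\,m(r)$, and the required estimate holds.

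Finally, if one component vanished, the other would be constant. We would then have $m(r)\leq C'+Cm(r)^\theta$ for a constant $C'$ and arbitrarily large $r$, which is impossible. So $u,v>0$. \qed

\section{The interface: Proof of Theorem \ref{thm:interface}}

Let $q=(1+|x|^2)^{d/2}$ and $f=P/q$. There are $c,\delta>0$ such that
\begin{equation}\label{grad}
|\nabla P|\geq c\xx^{d-1}\quad\mbox{in }\mathcal N:=\{|f|\leq\delta\}.
\end{equation}
Otherwise $f$ and $\xx^{1-d}\nabla P$ would both tend to zero along some sequence. A bounded subsequence would give a singular zero of $P$, and a divergent one a singular zero of $P_d$ on $\partial B_1$.

We have $|\nabla f-\nabla P/q|\leq C\delta/\xx$ in $\mathcal N$. After decreasing $\delta$, we may thus assume that $\nabla P\cdot\nabla f\geq|\nabla P|^2/(2q)$ there. The vector field $Z=\nabla P/(\nabla P\cdot\nabla f)$ satisfies $Z\cdot\nabla f=1$ and $|Z|\leq C\xx$. Its flow is therefore a diffeomorphism from $\{P=0\}\times[-\delta,\delta]$ onto $\mathcal N$.

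Let $(u_\lambda,v_\lambda)$ be given by Theorem \ref{thm:exist} for $\lambda P$, with $\lambda\geq1$. By property 1,
\begin{equation}\label{lambda}
|\lambda^{-1}u_\lambda-P^+|+|\lambda^{-1}v_\lambda-P^-|\leq C\lambda^{-1/2}q\quad\mbox{in }\R^n .
\end{equation}
So, for large $\lambda$, the function $w_\lambda$ has the sign of $P$ wherever $|f|\geq\delta$.

We claim that $\nabla w_\lambda\cdot\nabla P>0$ on $\{w_\lambda=0\}$ for large $\lambda$. Suppose that this fails at points $x_k$, for a sequence $\lambda_k\to\infty$. Then $x_k\in\mathcal N$. Put $R_k=\langle x_k\rangle$. Along a subsequence, $x_k/R_k$ tends to a point $y$, and $R_k^{-d}P(R_kx)$ tends to a harmonic polynomial $h$. By \eqref{grad}, $\nabla h(y)\neq0$. The pairs $\lambda_k^{-1}R_k^{-d}(u_{\lambda_k},v_{\lambda_k})(R_kx)$ solve \eqref{eps} with $\eps_k=(\lambda_kR_k^{d+1})^{-1/2}\to0$. By \eqref{lambda}, they converge locally uniformly to $(h^+,h^-)$. Corollary \ref{cor:flat} gives
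\[
\lambda_k^{-1}R_k^{2-2d}\,\nabla w_{\lambda_k}(x_k)\cdot\nabla P(x_k)\to2U'(0)|\nabla h(y)|^2>0,
\]
a contradiction.

Thus, along each flow line of $Z$ in $\mathcal N$, the function $w_\lambda$ passes from a negative to a positive value, and its derivative is positive at every zero. It therefore has exactly one zero on each line. By the implicit function theorem, $\{w_\lambda=0\}$ is a smooth graph over $\{P=0\}$ in the flow coordinates, and so the two hypersurfaces are isotopic.

For $n=2$, the polynomial $P=\mbox{Re}(z^d)-1$ satisfies both hypotheses, since $\nabla P=\nabla P_d\neq0$ for $z\neq0$ and $P(0)\neq0$. In polar coordinates its zero set is $\{r^d\cos d\vartheta=1\}$. This set consists of one unbounded curve in each of the $d$ sectors where $\cos d\vartheta>0$. \qed

\end{document}
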